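\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\vare}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Generic random walks on compact Lie groups at exponentially small scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that for $k\ge 6$ and almost every $k$-tuple in a compact simple Lie group, the simple random walk is equidistributed at scale $\eta$ after $O(\log(1/\eta))$ steps, which is the optimal order. In fact, every ball of radius $\eta$ then receives at least $1-o(1)$ times its Haar measure. This is one half of the two-sided estimate predicted by the spectral gap conjecture of Gamburd, Jakobson and Sarnak; the conjecture itself remains open. The main tool is a restricted projection theorem for polynomials whose degree grows like a power of $\log(1/\eta)$.
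\end{abstract}

\section{Introduction}

Our goal in this work is to determine how fast a random walk driven by generic elements of a compact Lie group spreads out. Let $G$ be a compact connected simple Lie group, and let $\mu$ be the uniform measure on $g_1^{\pm1},\dots,g_k^{\pm1}\in G$. The law of the walk at time $n$ has at most $(2k)^n$ atoms, so the walk cannot be equidistributed at scale $\eta$ before time $c\log(1/\eta)$. If $\mu$ has a spectral gap, then it is equidistributed at that scale at time $C\log(1/\eta)$.

The first measures with a spectral gap were arithmetic, see \cite{LPS} and the references there. Bourgain and Gamburd \cite{BG08,BG12}, and then Benoist and de Saxc\'e \cite{BdS}, proved that there is a gap whenever the $g_i$ have algebraic entries and generate a dense subgroup. In the language of \cite{MMSG}, these proofs combine the \emph{local randomness} of $G$ with a gain of entropy under convolution. Gamburd, Jakobson and Sarnak \cite{GJS} conjectured that Haar almost every tuple in $\mathrm{SU}(2)$ has a spectral gap. Zero-one laws are known \cite{Fisher,PS}, but the conjecture is open for every $k$. Without a gap, the methods of Dolgopyat \cite{Dol} and Varj\'u \cite{Varju} give equidistribution at time $\log^A(1/\eta)$ with $A>1$. To our knowledge, the optimal order has been established in the literature only where a gap is known.

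What is missing in the generic case is the first step of the Bourgain--Gamburd argument: one needs the walk at time $n$ to avoid small sets of size $e^{-Cn}$. A word of length $n$ is a polynomial of degree $n$ in the generators, and its zeros may cluster. For this reason the available estimate, due to Kaloshin and Rodnianski \cite{KR}, only reaches the scale $e^{-Cn^2}$.

We will obtain the optimal order for almost every tuple of at least six elements, see Theorem~\ref{thm:main}. The proof has two new ingredients. We let one generator move along a very short arc, so short that all words of length $n$ are essentially polynomials of degree $O(n^{1/5})$ on it. The first ingredient is an isoperimetric inequality. It implies that the walk, viewed as a random \emph{function} on the arc, is not concentrated at scale $e^{-Cn}$. The second ingredient, Theorem~\ref{thm:proj}, transfers this information from the function to its value at a typical point.

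For polynomials of a fixed degree, such a transfer is provided by the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, which relies on decoupling. We need the degree to grow polynomially in $\log(1/\eta)$, and we give a direct proof. It borrows two ideas: recovering a polynomial step by step from a short interval, as in the Linnik--Karatsuba approach to Vinogradov's mean value theorem (see \cite{CHL}), and localizing the frequency, as in the work of Pramanik and Seeger \cite{PrS}. The isoperimetric argument combines a pruning device familiar from Erschler's work on F{\o}lner sets \cite{Er} with the leading coefficient computation behind the ping-pong lemma.

The results are stated in Section~\ref{s:results}, and Section~\ref{s:prelim} collects the tools we quote. Theorem~\ref{thm:proj} is proved in Section~\ref{s:proj}. Section~\ref{s:words} gives a Diophantine estimate for a special class of words, which leads to the isoperimetric inequality in Section~\ref{s:iso}. In Section~\ref{s:escape} we show that the walk escapes from points and from subspaces. The main theorems are deduced in Section~\ref{s:end}.

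\section{Basic definitions and statement of results}\label{s:results}

Throughout, $G$ is a compact connected simple Lie group of dimension $d_0$ with Lie algebra $\gfr$, equipped with the metric given by the Killing form. The open ball of radius $\eta$ around $x$ is denoted by $x_\eta$, the $\eta$-neighborhood of a set $A$ by $A_\eta$, and the Haar measure of $A$ by $|A|$. We put $P_\eta=\one_{1_\eta}/|1_\eta|$ and $\nu_\eta=\nu*P_\eta$. For $(g_1,\dots,g_k)\in G^k$ let
\[
\mu=\frac1{2k}\sum_{i=1}^k\bigl(\delta_{g_i}+\delta_{g_i^{-1}}\bigr),
\]
and let $\mu^{(n)}$ be its $n$-fold convolution.

\begin{theorem}[Equidistribution at exponentially small scales]\label{thm:main}
Suppose $k\ge6$. There exists $C=C(G,k)$ such that for Haar almost every $(g_1,\dots,g_k)\in G^k$ we have
\[
\mu^{(n)}(x_\eta)\ge(1-o(1))\,|1_\eta|\qquad\text{as }\eta\to0,
\]
uniformly in $x\in G$ and $n\ge C\log(1/\eta)$. In particular, $\|\mu^{(n)}_\eta-1\|_1\to0$ in the same range.
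\end{theorem}

Together with the count of atoms above, this shows that the mixing time at scale $\eta$ is almost surely of exact order $\log(1/\eta)$. The theorem follows from the next one, where $\pi(\omega)=\int\pi\,d\omega$.

\begin{theorem}[Spectral gap off a small set of trajectories]\label{thm:gap}
Suppose $k\ge6$. There exists $C=C(G,k)$ such that for almost every $(g_1,\dots,g_k)$ and every large $D$, there are an integer $N\le C\log D$ and a measure $0\le\omega\le\mu^{(N)}$ with the following properties.
\begin{enumerate}
\item {\rm(Almost full mass)} $\omega(G)\to1$ as $D\to\infty$.
\item {\rm(Decay)} $\|\pi(\omega)\|_\op\le D^{-8}$ for all $\pi\in\widehat G$ with $D\le\dim\pi\le D^2$.
\end{enumerate}
\end{theorem}

Our last result concerns polynomials only. We write $\|f\|_I$ for the supremum of $|f|$ on $I$.

\begin{theorem}[Restricted projections in growing degree]\label{thm:proj}
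Let $0<\theta<1/10$, and let $M$ be large in terms of $\theta$. Suppose $Y_t\subset\mathbb R$ depends measurably on $t\in[0,1]$ and $\#Y_t\le e^{\theta M}$. Let $\F$ be the set of real polynomials $f$ of degree at most $M^{2/9}$ with $\|f\|_{[0,1]}\le2$ and
\[
\bigl|\{t\in[0,1]:\dist(f(t),Y_t)\le e^{-M}\}\bigr|\ge 1/M .
\]
Then $\F$ is a union of at most $e^{15\sqrt\theta M}$ sets of $\|\cdot\|_{[0,1]}$-diameter at most $e^{-M/2}$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We do not prove the spectral gap conjecture. It amounts to Theorem~\ref{thm:gap} with $\omega=\mu^{(N)}$, or equivalently to the upper bound $\mu^{(n)}(x_\eta)\ll|1_\eta|$ for every $x$, see \cite[Theorem 2.10]{MMSG}. Theorem~\ref{thm:main} gives that bound only for most $x$.
\item Theorem~\ref{thm:proj} does not control exponentially rare families of polynomials, for instance those with a zero of high order near a given point. This is why some trajectories have to be discarded.
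\item Six generators are needed to bring the degree below $M^{2/9}$. We do not treat $2\le k\le5$.
\end{enumerate}
\end{remark}

\section{Preliminaries and notation}\label{s:prelim}

We write $X\ll Y$ or $X=O(Y)$ for $|X|\le CY$. Implied constants are absolute in Section~\ref{s:proj}, and may depend on $G$ and $k$ elsewhere. The cardinality of a finite set $A$ is $\#A$.

\subsection{Harmonic analysis}
As $P_\eta$ is a class function, $\pi(P_\eta)$ is a scalar $\widehat P_\eta(\pi)$ for every $\pi\in\widehat G$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_{\pi\in\widehat G}(\dim\pi)^2|\widehat P_\eta(\pi)|^2=\|P_\eta\|_2^2\ll\eta^{-d_0}.
\end{equation}
The group $G$ is $1$-locally random, see \cite{Saxce} and \cite[Proposition 5.3]{MMSG}. Hence
\begin{equation}\label{eq:LR}
|\widehat P_\eta(\pi)-1|\ll\eta\dim\pi .
\end{equation}
We also use that $\sum_\pi(\dim\pi)^{-2}<\infty$, see \cite{LL}, and that for probability measures $\nu$ we have $\|(\nu*\nu)_\eta\|_2\ll\|\nu_\eta*\nu_\eta\|_2$, see \cite[Lemma 10.4]{MMSG}.

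It is classical that almost every tuple generates a dense subgroup. For such a tuple $\|\pi(\mu)\|_\op<1$ for every nontrivial $\pi\in\widehat G$, so $\mu^{(n)}$ converges weakly to the Haar measure.

\begin{theorem}[Flattening, {\cite[Lemma 2.5]{BdS}}]\label{thm:flat}
Given $\alpha,\kappa>0$, there is $\vare>0$ such that the following holds for small $\eta$. Let $\nu$ be a symmetric probability measure on $G$ with $\|\nu_\eta\|_2^2\ge\eta^{-\alpha}$. Suppose that
\begin{equation}\label{eq:NC}
\nu(xH_\varrho\,y)\le\eta^{-\vare}\varrho^{\kappa}
\end{equation}
for all $\varrho\ge\eta$, all $x,y\in G$, and all proper closed connected subgroups $H$. Then $\|\nu_\eta*\nu_\eta\|_2\le\eta^{\vare}\|\nu_\eta\|_2$.
\end{theorem}

\subsection{Polynomials}
Let $f$ be a real polynomial of degree at most $K$, where $K\ge1$. For an interval $I$ and a subset $S\subseteq I$ of positive measure, the inequalities of Markov and Remez \cite{BE} state that
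\begin{equation}\label{eq:remez}
\|f'\|_I\le 2K^2\|f\|_I/|I|,\qquad \|f\|_I\le(4|I|/|S|)^K\|f\|_S .
\end{equation}
Consider a set of such polynomials that has diameter at most $R\varrho$ in some norm, where $R\ge1$. By a volume comparison, it is a union of at most $(5R)^{K+1}$ sets of diameter at most $\varrho$, and it has at most that many $\varrho$-separated points. We call this the \emph{packing bound}.

Put $e(y)=e^{2\pi iy}$. The \emph{oscillation} of $f$ on $I$ is $\max_If-\min_If$.

\begin{lem}\label{lem:vdc}
There is an absolute constant $C_1\ge1$ such that if the oscillation of $f$ on $I$ is at least $e^{C_1K}$, then $|\int_Ie(f)|\le|I|/100$.
\end{lem}

\begin{proof}
We may assume $I=[0,1]$. Then $\|f'\|_I\ge e^{C_1K}$. By \eqref{eq:remez}, we have $|f'|\ge800^{-K}e^{C_1K}$ outside a set of measure at most $1/200$. The set where this holds is a union of $O(K)$ intervals on which $f'$ is monotone. Integration by parts bounds the integral over each of them by $O(800^Ke^{-C_1K})$.
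\end{proof}

\section{A restricted projection theorem in growing degree}\label{s:proj}

In this section we prove Theorem~\ref{thm:proj}. We attach to each $f\in\F$ a nested sequence of intervals. We then show that $f$ can be recovered from its restriction to the last interval with little extra information.

Put $K=M^{2/9}$ and
\[
\Delta=e^{C_1K},\quad\Gamma=4M8^K\Delta,\quad\tau=\frac1{200\Gamma},\quad\beta=\frac{\tau}{M^3},\quad E=\lceil\log_2(M^2\Gamma/\beta)\rceil .
\]
Each of $\Delta,\Gamma,1/\tau,1/\beta,2^E$ is $e^{O(K)}$, and $K^4=o(M)$.

\subsection{Localizing the frequency}

\begin{lem}\label{lem:freq}
There is a set of $e^{O(K)}$ real numbers $\xi$ with $e^{(1-2\theta)M}\le|\xi|\le2e^M$, and there are functions $\psi_{\xi,t}$ on $\mathbb R$, with the following properties.
\begin{enumerate}
\item The Fourier transform of $\psi_{\xi,t}$ is supported in $[-\tau|\xi|,\tau|\xi|]$, and we have $\|\psi_{\xi,t}\|_\infty\ll1$ and $\|\psi_{\xi,t}\|_1\ll e^{(\theta-1)M}$.
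\item For every $f\in\F$ there is $\xi$ such that $\bigl|\int_0^1e(\xi f(t))\,\psi_{\xi,t}(f(t))\,dt\bigr|\ge\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Convolve the indicator function of the $2e^{-M}$-neighborhood of $Y_t$ with the Fej\'er kernel whose spectrum is $[-e^M,e^M]$, and call the result $\Psi_t$. Then $0\le\Psi_t\le1$ and $\|\Psi_t\|_1\le4e^{(\theta-1)M}$. Moreover $\Psi_t\gg1$ within distance $e^{-M}$ of $Y_t$. Thus $\int_0^1\Psi_t(f(t))\,dt\gg1/M$ for all $f\in\F$.

Take a smooth partition of unity in the variable $\log|\zeta|$, where $\zeta$ is the frequency, of mesh $\tau/10$. Each of its members is supported in an interval $|\zeta-\xi|\le\tau|\xi|$, and their inverse Fourier transforms are uniformly bounded in $L^1$. There are $O(M/\tau)$ members with $\xi$ in the stated range. They give pieces of $\Psi_t$ of the form $e(\xi y)\psi_{\xi,t}(y)$, and these satisfy (1).

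The rest of $\Psi_t$ has frequencies at most $2e^{(1-2\theta)M}$. So it is bounded by $O(e^{(1-2\theta)M}\|\Psi_t\|_1)=O(e^{-\theta M})$. Therefore one of the pieces contributes $\gg\tau/M^2$ to the integral, which gives (2).
\end{proof}

From now on we fix $\xi$ and consider only those $f$ that satisfy (2) with this $\xi$. Put
\[
\lambda=|\xi|,\qquad\Lambda=4\pi\tau\lambda,\qquad\psi_t^{[r]}=\Lambda^{-r}\frac{d^r}{dy^r}\psi_{\xi,t}\quad(r\ge0).
\]
Bernstein's inequality gives $\|\psi_t^{[r]}\|_\infty\ll2^{-r}$ and $\|\psi_t^{[r]}\|_1\ll e^{(\theta-1)M}$. In particular, $\psi_t^{[r]}(y)$ and $e(\xi y)\psi_t^{[r]}(y)$ are $O(\lambda)$-Lipschitz. For a dyadic interval $I$ let
\[
A_f(I,r)=\frac1{|I|}\int_Ie(\xi f(t))\,\psi_t^{[r]}(f(t))\,dt .
\]

\subsection{Itineraries}
The \emph{itinerary} of $f$ is a sequence of pairs $(I,r)$. It starts at $([0,1],0)$ and continues by the following rule.
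\begin{itemize}
\item (Jump) If there are a dyadic $I'\subset I$ with $|I'|=2^{-E}|I|$ and $r'\ge0$ such that $|A_f(I',r')|\ge2|A_f(I,r)|$, move to such a pair $(I',r')$.
\item (Halving) Otherwise move to $(I',r)$, where $I'$ is a half of $I$ with $|A_f(I',r)|\ge|A_f(I,r)|$.
\end{itemize}
We stop as soon as $|I|\le e^{-\sqrt\theta M}$.

Along the itinerary $|A_f|$ does not decrease, and $\beta\le|A_f(I,r)|\ll2^{-r}$. Hence there are $O(K)$ jumps, and all values of $r$ are $O(K)$. An itinerary is determined by its last interval, the positions of the jumps and the values of $r$. So there are at most $e^{\sqrt\theta M+o(M)}$ itineraries. Fix one, and let $\F'$ be the set of polynomials that follow it.

\begin{lem}[The last interval]\label{lem:last}
Let $(I,r)$ be the last pair. Then $\F'$ is a union of at most $e^{6\sqrt\theta M}$ sets of $\|\cdot\|_I$-diameter at most $2/\lambda$.
\end{lem}

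\begin{proof}
Let $\Sigma_t=\{y:|\psi_t^{[r]}(y)|\ge\beta/2\}$. By the Lipschitz bound and the $L^1$ bound, a $1/\lambda$-separated subset of $\Sigma_t$ has $O(\beta^{-2}e^{\theta M})$ points. So $\Sigma_t$ is covered by $e^{2\theta M}$ intervals of length $2/\lambda$. Since $|A_f(I,r)|\ge\beta$, every $f\in\F'$ satisfies $f(t)\in\Sigma_t$ for a proportion at least $\beta^2$ of $t\in I$.

Let $m=\lceil2/\sqrt\theta\rceil$. By \eqref{eq:remez}, every $f\in\F'$ differs on $I$ from a Taylor polynomial of degree less than $m$ by at most $2(2K^2|I|)^m\le1/\lambda$.

Let $\mathcal Q\subset\F'$ be a maximal $1/\lambda$-separated subset for $\|\cdot\|_I$. Choose $t_1,\dots,t_m\in I$ independently and uniformly. Given $f\in\mathcal Q$, with probability at least $(\beta^2/2)^m$ these points are $\beta^2|I|/(4m)$-separated and $f(t_i)\in\Sigma_{t_i}$ for all $i$. So some separated tuple works for a proportion $(\beta^2/2)^m$ of $\mathcal Q$.

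Sort these polynomials into $e^{2\theta mM}$ classes, according to the intervals containing $f(t_1),\dots,f(t_m)$. By Lagrange interpolation, each class has $\|\cdot\|_I$-diameter at most $e^{O(mK)}/\lambda$. By the packing bound it has $e^{O(mK^2)}$ elements. Thus $\#\mathcal Q\le e^{2\theta mM+o(M)}\le e^{6\sqrt\theta M}$.
\end{proof}

\begin{lem}[Undoing a halving]\label{lem:half}
Suppose the itinerary leaves $(I,r)$ by a halving. Suppose $f_1,\dots,f_l\in\F'$ satisfy $\|f_i-f_j\|_I\le\Gamma/\lambda$, and that $f_i-f_j$ has oscillation at least $\Delta/\lambda$ on $I$ whenever $i\ne j$. Then $l\le19$.
\end{lem}

\begin{proof}
We may assume that $a=|A_{f_1}(I,r)|$ is the least of the numbers $|A_{f_i}(I,r)|$. Note that $a\ge\beta$. Let $I'$ range over the dyadic subintervals of $I$ of length $2^{-E}|I|$. As $f_1$ does not jump at this stage,
\begin{equation}\label{eq:nojump}
|A_{f_1}(I',r')|<2a\qquad\text{for all $I'$ and all $r'\ge0$}.
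\end{equation}

Put $h_i=f_i-f_1$, and let $y$ be the value of $h_i$ at the center of $I'$. By \eqref{eq:remez}, $\lambda|h_i-y|\le2K^2\Gamma2^{-E}\le\beta/M$ on $I'$. Hence $A_{f_i}(I',r)$ is within $a/10$ of $A_{f_1+y}(I',r)$. The Taylor expansion of the entire function $\psi_t^{[r]}$ gives
\[
A_{f_1+y}(I',r)=e(\xi y)\sum_{j\ge0}\frac{(\Lambda y)^j}{j!}A_{f_1}(I',r+j).
\]
We have $\Lambda|y|\le4\pi/200$. So by \eqref{eq:nojump} the terms with $j\ge1$ contribute at most $a/5$.

Define $u$ on $I$ by $u=A_{f_1}(I',r)$ on each $I'$; then $|u|\le2a$. Replacing $e(\xi y)$ by $e(\xi h_i(t))$ costs at most another $a/10$. Averaging over $I'$, we get
\[
\Bigl|\frac1{|I|}\int_Iu(t)\,e(\xi h_i(t))\,dt\Bigr|\ge\frac a2\qquad(1\le i\le l).
\]
By Lemma~\ref{lem:vdc}, the functions $e(\xi h_i)$ have pairwise inner products at most $1/100$ in modulus, for the normalized measure on $I$. Multiply the last integrals by suitable phases, add them, and apply the Cauchy--Schwarz inequality. This gives $(la/2)^2\le4a^2(l+l^2/100)$, and so $l\le19$.
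\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
We start from the decomposition of $\F'$ in Lemma~\ref{lem:last} and refine it while following the itinerary backwards. At each stage, the pieces will have diameter at most some $\varrho\le4M\Delta/\lambda$ on the current interval.

Suppose $I'$ was reached from $I$ by a halving. By \eqref{eq:remez}, a piece has $\|\cdot\|_I$-diameter at most $8^K\varrho\le\Gamma/\lambda$. Choose in it a maximal subset whose differences have oscillation at least $\Delta/\lambda$ on $I$. By Lemma~\ref{lem:half}, this splits the piece into at most $19$ parts, within each of which differences have oscillation at most $2\Delta/\lambda$ on $I$. These differences are bounded by $\varrho$ on $I'$. So each part has $\|\cdot\|_I$-diameter at most $\varrho+2\Delta/\lambda$. There are at most $1.5\sqrt\theta M$ halvings, so the bound on $\varrho$ persists.

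Suppose $I'$ was reached from $I$ by a jump. Then a piece has $\|\cdot\|_I$-diameter at most $2^{(E+2)K}\varrho$. By the packing bound, it splits into $e^{O(K^3)}$ parts of diameter at most $\varrho$.

At the end, the pieces have diameter at most $4M\Delta/\lambda\le e^{-M/2}$ on $[0,1]$. Summing over all $\xi$ and all itineraries, their number is at most
\[
e^{\sqrt\theta M+o(M)}\cdot e^{6\sqrt\theta M}\cdot19^{1.5\sqrt\theta M}\cdot e^{O(K^4)}\le e^{15\sqrt\theta M}.\qedhere
\]
\end{proof}

\section{Words with a hierarchical structure}\label{s:words}

The purpose of this section is a Diophantine estimate for words in which each generator occurs much less often than the previous one. Sections~\ref{s:words}--\ref{s:escape} only involve $\Ad(g_i)$. In these sections we therefore identify $G$ with $\Ad(G)\subset\End(\gfr)$ and measure distances in the Hilbert--Schmidt norm.

\subsection{Parameters}
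The group $G$ acts irreducibly and unitarily on $\gfr_{\mathbb C}$. Let $u:\mathbb R/2\pi\mathbb Z\to G$ be a strictly dominant one-parameter subgroup of a maximal torus. Let $v_+$ be a unit highest root vector, and $v_-=\overline{v_+}$. Then $u(t)$ is a trigonometric polynomial of some degree $m_0$, and the coefficient of $e^{\pm im_0t}$ is the orthogonal projection onto $\mathbb Cv_\pm$.

For $2\le j\le6$ we write
\[
g_j=a_j\,u(t_j)\,b_j ,
\]
with $a_j,b_j\in G$ and $t_j\in\mathbb R/2\pi\mathbb Z$ independent and uniform. Then $g_j$ is Haar distributed. For $\sigma=\pm1$, the coefficient of $e^{im_0t_j}$ in $g_j^\sigma$ is the operator $v\mapsto\langle v,q_j^\sigma\rangle p_j^\sigma$, where
\[
p_j^+=a_jv_+,\qquad q_j^+=b_j^{-1}v_+,\qquad p_j^-=b_j^{-1}v_-,\qquad q_j^-=a_jv_- .
\]
Note that $p_j^{-\sigma}=\overline{q_j^\sigma}$. We call $(p_j^\sigma,q_{j'}^{\sigma'})$ a \emph{pair of level} $\min(j,j')$. It is \emph{cancelling} if $j=j'$ and $\sigma'=-\sigma$; in that case the two vectors are orthogonal. Put $L=8d_0$.

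\begin{lem}\label{lem:generic}
For almost every choice of $g_1$ and the $a_j,b_j$, there is $\gamma\in(0,1)$ with the following properties.
\begin{enumerate}
\item $|\langle g_1^ip,q\rangle|\ge\gamma$ for all $|i|<L$ and all pairs $(p,q)$, unless $i=0$ and the pair is cancelling.
\item If $q=q_6^{\pm}$ and $v\in Gv_+\cup Gv_-$, then $|\langle g_1^iv,q\rangle|<\gamma$ for at most $L/8$ values of $i\in\{0,\dots,L-1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The finitely many expressions in (1) are real analytic functions on a connected manifold. None of them vanishes identically, by irreducibility and because $g\mapsto g^i$ is onto for $i\neq0$. This proves (1).

For (2), decompose $\gfr_{\mathbb C}$ with respect to the maximal torus containing $g_1$. Almost surely $q$ has a nonzero component in every root space. The vector $v$ is nilpotent and nonzero, so it has a nonzero component in some root space. Root spaces are one-dimensional. Therefore $\langle g_1^iv,q\rangle$ is a nontrivial linear combination of the sequences $\chi(g_1)^i$, where $\chi$ runs over the $m\le d_0$ distinct weights.

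For distinct integers $i_1,\dots,i_m$, the function $\det(\chi(g)^{i_l})_{\chi,l}$ on the torus is not identically zero. Indeed, at a point of the complexified torus where the $\chi$ take distinct positive values, it is a generalized Vandermonde determinant. So for almost every $g_1$ our sequence has fewer than $d_0=L/8$ zeros, whatever $v$ is. Now (2) follows from the compactness of $Gv_+\cup Gv_-$.
\end{proof}

Fix $g_1$ and the $a_j,b_j$ as in the lemma, and fix $g_7,\dots,g_k$ arbitrarily.

\subsection{The Diophantine estimate}
Let $F$ be the free group on $s_1,\dots,s_k$. Its elements act on $\gfr_{\mathbb C}$ through $s_i\mapsto g_i$. Let $J$ be a large integer. Put $\W_1=\{s_1^i:|i|<L\}$. For $2\le j\le5$, let $\W_j$ consist of all
\begin{equation}\label{eq:word}
w=h_r\,s_j^{\sigma_r}\,h_{r-1}\cdots h_1\,s_j^{\sigma_1}\,h_0,\qquad 0\le r\le4J,\quad h_i\in\W_{j-1},
\end{equation}
that are \emph{reduced}, meaning that $h_i\ne1$ whenever $0<i<r$ and $\sigma_{i+1}=-\sigma_i$. By induction, $\log\#\W_j\ll J^{j-1}$.

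If the $h_i$ do not involve $s_j$ and $r\ge1$, then $\langle wp,q\rangle$ is a trigonometric polynomial in $t_j$ of degree at most $rm_0$. Its coefficient of $e^{irm_0t_j}$ is
\begin{equation}\label{eq:lead}
\langle h_0p,q_j^{\sigma_1}\rangle\;\prod_{i=1}^{r-1}\langle h_ip_j^{\sigma_i},q_j^{\sigma_{i+1}}\rangle\;\langle h_rp_j^{\sigma_r},q\rangle .
\end{equation}

\begin{proposition}\label{prop:dioph}
There is $C_2=C_2(G)$ such that the following holds for almost every $(t_2,\dots,t_5)$ and all large $J$. If $2\le j\le5$, $w\in\W_j$, and $(p,q)$ is a pair of level greater than $j$, then
\[
|\langle wp,q\rangle|\ge e^{-C_2J^j},
\]
unless $w=1$ and the pair is cancelling.
\end{proposition}

\begin{proof}
We argue by induction on $j$. Denote the lower bound at the previous level by $e^{-W}$. For $j=2$ we take $e^{-W}=\gamma$, by Lemma~\ref{lem:generic}. In all cases $W\ll J^{j-1}$ once $J$ is large.

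Let $w$ be as in \eqref{eq:word}; we may assume $r\ge1$. All pairs in \eqref{eq:lead} have level at least $j$. The two outer ones are not cancelling, and an inner one can be cancelling only if $h_i\ne1$. So \eqref{eq:lead} has modulus at least $e^{-(4J+1)W}$.

Up to a factor of modulus one, $\langle wp,q\rangle$ is a polynomial in $e^{it_j}$ of degree $2rm_0\le8m_0J$ with this leading coefficient. Put $\delta=e^{-J}/\#\W_j$. Outside a set of $t_j$ of measure $O(J\delta)$, the point $e^{it_j}$ is at distance at least $\delta$ from all the roots. There we have
\[
|\langle wp,q\rangle|\ge e^{-(4J+1)W}\delta^{8m_0J}\ge e^{-O(J^j)} .
\]
The union of the exceptional sets over $w$, $p$ and $q$ has measure $O(Je^{-J})$. The claim follows from the Borel--Cantelli lemma.
\end{proof}

Fix $t_2,\dots,t_5$ as in the proposition. The only remaining parameter is $t=t_6$, and we write $w(t)\in G$ for the value of $w\in F$.

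\section{An isoperimetric inequality}\label{s:iso}

Let $J$ be large and $n=J^5$. Let $I$ be an arc with $e^{-J^4}\le|I|\le2e^{-J^4}$, and choose $R=4m_0J+1$ equally spaced points $z_1,\dots,z_R$ in $I$. The homomorphism
\[
\phi:F\to G^R,\qquad\phi(w)=(w(z_1),\dots,w(z_R)),
\]
makes $F$ act on $G^R$ by left translations. We give $G^R$ the maximum metric. In this section we show that an almost invariant subset of $G^R$ must be large.

\begin{proposition}[Isoperimetric inequality]\label{prop:iso}
There are $\vare_0,c_3,C_3>0$, depending only on $G$, such that the following holds for all large $J$ and all $I$. Suppose $A\subseteq G^R$ has positive measure and $|s_jA\setminus A|\le\vare_0|A|$ for $1\le j\le6$. Then $A$ contains $e^{c_3n}$ points at mutual distances at least $e^{-C_3n}$.
\end{proposition}

\subsection{Tilings}
We replace $G^R$ and $A$ by their products with the Bernoulli shift $[0,1]^F$. After a null set is discarded, the action of $F$ is free and measure preserving. A \emph{segment} is a set of the form $\{x,s_1x,\dots,s_1^{L-1}x\}$. Put $N_1=L$ and $N_j=(N_{j-1}/4)^J$. Since $L\ge16$, we have $\log N_j\gg J^{j-1}$.

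\begin{definition}
A \emph{$j$-tiling} of a Borel set $B$ is a Borel partition of $B$ into finite sets, called tiles, with the following properties. Each tile is a disjoint union of segments and has at least $N_j$ points. Any two points $x,y$ of a tile satisfy $y\in\W_jx$.
\end{definition}

\begin{lem}\label{lem:tile}
Let $2\le j\le6$ and $\vare\ge\vare_0$. Suppose $B\subseteq A$ has a $(j-1)$-tiling and $|B|\ge(1-\vare)|A|$. Then there is a union of tiles $B'\subseteq B$ with $|B'|\ge(1-6\vare)|A|$ such that:
\begin{enumerate}
\item Every tile $T\subseteq B'$ has at least $\#T/2$ \emph{exits}, that is, pairs $(y,\sigma)$ with $y\in T$, $\sigma=\pm1$ and $s_j^\sigma y\in B'$.
\item If $j\le5$, then $B'$ has a $j$-tiling.
\end{enumerate}
\end{lem}

\begin{proof}
Form a graph whose vertices are the tiles, with one edge for each $y$ such that $y,s_jy\in B$. The set of these $y$ has measure at least $(1-3\vare)|A|$.

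Delete all tiles $T$ of degree less than $\#T/2$, repeat this countably many times, and let $B'$ be what remains. Then (1) holds. In each round, the measure of the deleted edges is at most half the measure of the deleted tiles. The remaining edges have measure at most $|B'|$. Hence
\[
(1-3\vare)|A|\le|B'|+\tfrac12(|A|-|B'|),
\]
which is the asserted bound on $|B'|$.

A non-backtracking path in the graph spells a reduced expression of the form \eqref{eq:word}. There, $h_i$ carries the point at which the path enters a tile to the point at which it leaves. Since the action is free, the graph is a forest. On $B'$ its degrees are bounded and at least $N_{j-1}/2$. So a ball of radius $J$ contains at least $N_j$ tiles.

Choose a maximal Borel set of tiles at mutual distances greater than $2J$, which is possible by \cite{KST}. Assign every tile of $B'$ to a nearest chosen tile, breaking ties in a Borel way. Each resulting class contains a ball of radius $J$ and has diameter at most $4J$. The unions of these classes form a $j$-tiling.
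\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
By Rokhlin's lemma, the whole space can be partitioned into segments, up to a set of measure $\vare_0|A|$. The segments that meet both $A$ and its complement have measure at most $2L\vare_0|A|$. So a subset of $A$ of measure at least $(1-(2L+1)\vare_0)|A|$ has a $1$-tiling. Choose $\vare_0$ with $6^5(2L+1)\vare_0<1$. Five applications of Lemma~\ref{lem:tile} give a nonempty $B'\subseteq A$ with a $5$-tiling in which every tile $T$ has at least $\#T/2$ exits for $s_6$. We drop the index $6$ from $s_6$, $p_6^\sigma$ and $q_6^\sigma$.

Given $x\in T$ and a sign $\sigma$, call an exit $(hx,\sigma')$ of $T$ \emph{good} if $|\langle hp^\sigma,q^{\sigma'}\rangle|\ge\gamma$. As $hx$ runs through a segment, $hp^\sigma$ runs through $v,g_1v,\dots,g_1^{L-1}v$ for some $v\in Gv_+\cup Gv_-$. By Lemma~\ref{lem:generic}(2), at most $\#T/4$ exits are not good. So at least $N_5/4$ exits are good.

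Fix $x_0\in B'$ and a sign $\sigma_0$. For $i=1,\dots,J$ in turn, choose an exit $(h_ix_{i-1},\sigma_i)$ that is good for $x_{i-1}$ and $\sigma_{i-1}$, and put $x_i=s^{\sigma_i}h_ix_{i-1}$. This gives at least $(N_5/4)^J\ge e^{c_3n}$ sequences of choices. Each of them produces a word
\[
w=s^{\sigma_J}h_J\cdots s^{\sigma_1}h_1\qquad\text{with }wx_0\in A .
\]
It remains to show that the elements $\phi(w)$ are separated.

Let $w,w'$ come from two sequences that first differ at step $i$. Then
\[
w'w^{-1}=s^{\sigma'_J}h'_J\cdots h'_{i+1}s^{\sigma'_i}\,(h_i'h_i^{-1})\,s^{-\sigma_i}h_{i+1}^{-1}\cdots h_J^{-1}s^{-\sigma_J}.
\]
We apply \eqref{eq:lead} with $j=6$, choosing unit vectors $p,q$ that make the two outer factors equal to $1$. The inner factors are of three kinds.
\begin{itemize}
\item The factors coming from $h'_l$ with $l>i$ have modulus at least $\gamma$, because the exits are good.
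\item So do those coming from $h_l^{-1}$. Indeed, $p^{-\sigma}=\overline{q^\sigma}$ gives
$\langle h_l^{-1}p^{-\sigma_l},q^{-\sigma_{l-1}}\rangle=\langle h_lp^{\sigma_{l-1}},q^{\sigma_l}\rangle$.
\item The middle factor is $\langle h_i'h_i^{-1}p^{-\sigma_i},q^{\sigma'_i}\rangle$. The word $h_i'h_i^{-1}$ joins two points of one tile, so it lies in $\W_5$. The pair is cancelling only if $\sigma'_i=\sigma_i$, and then $h'_i\ne h_i$. By Proposition~\ref{prop:dioph}, this factor has modulus at least $e^{-C_2n}$.
\end{itemize}
Thus, up to a factor of modulus one, $\langle((w'w^{-1})(t)-1)p,q\rangle$ is a polynomial in $e^{it}$ of positive degree less than $R$. Its leading coefficient has modulus at least $\gamma^{2J}e^{-C_2n}$. One of the $R$ points $e^{iz_l}$ is at distance at least $|I|/(4R)$ from all its roots. Therefore
\[
d(\phi(w),\phi(w'))\ge\gamma^{2J}e^{-C_2n}\bigl(|I|/4R\bigr)^{R}\ge e^{-C_3n}
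\]
for large $J$, with $C_3$ depending only on $G$.
\end{proof}

\subsection{Non-concentration on an arc}
Let $w_n$ denote the simple random walk on $F$ at time $n$. The passage from isoperimetry to return probabilities is standard, and we include it for completeness.

\begin{corollary}\label{cor:arc}
There are $c_4,C_4>0$, depending only on $G$ and $k$, such that for all large $J$, all $I$, and all $Z\subseteq G^R$ of diameter at most $e^{-C_4n}$, we have $\mathbb P(\phi(w_n)\in Z)\le e^{-c_4n}$.
\end{corollary}

\begin{proof}
Let $T$ be the averaging operator of the walk on $L^2(G^R)$. Put $\delta=e^{-C_3n}/5$ and $\vartheta=e^{-c_3n/2}$. Let $B$ be the ball of radius $\delta$ around $1$, and $f_j=T^j\one_B$. Then $f_j(x)$ is the probability that $\phi(w_j)$ lies within $\delta$ of $x$. So $\{f_j\ge\vartheta\}$ is covered by $1/\vartheta$ balls of radius $2\delta$.

Put $A=\bigcup_{j\le n}\{f_j\ge\vartheta\}$. For large $J$, no subset of $A$ satisfies the conclusion of Proposition~\ref{prop:iso}. Hence no subset of $A$ satisfies its hypothesis.

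We claim that $\|\one_AT\one_A\|_\op\le1-c$, where $c=(\vare_0/3k)^2$. Otherwise there is a unit vector $f\ge0$ supported in $A$ with $\langle Tf,f\rangle>1-c$. The Cauchy--Schwarz inequality then gives $\sum_i\|s_if^2-f^2\|_1\le3k\sqrt c=\vare_0$. So some level set of $f^2$ satisfies the hypothesis of Proposition~\ref{prop:iso}, which is a contradiction.

By induction on $j\le n$, we have $f_j\le(\one_AT\one_A)^j\one_B+j\vartheta$. Suppose a ball $B'$ of radius $\delta/2$ has probability $\rho$ under the law of $\phi(w_n)$. Then $f_n\ge\rho$ on $B'$. Comparing $L^2$ norms, we obtain
\[
\rho\le n\vartheta+(1-c)^n(|B|/|B'|)^{1/2}\le n\vartheta+(1-c)^ne^{O(R)} .
\]
Since $R=O(J)=o(n)$, the claim follows.
\end{proof}

\section{Escape from points and from subspaces}\label{s:escape}

We now pass from the arc to a typical point of it.

\begin{definition}
We say that $\mu$ \emph{escapes} from a class of subsets of $\End(\gfr)$, with constants $\theta,C>0$, if
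\[
\mu^{(n)}\Bigl(\bigcup_i(Z_i)_{e^{-Cn}}\Bigr)\to0\qquad\text{as }n\to\infty,
\]
uniformly over all families of at most $e^{\theta n}$ members $Z_i$ of the class.
\end{definition}

\begin{proposition}\label{prop:points}
For almost every $(g_1,\dots,g_k)$, the measure $\mu$ escapes from points, with constants depending only on $G$ and $k$.
\end{proposition}

\begin{proof}
By Fubini's theorem, it suffices to prove this for almost every $t$, with the other data fixed as in Section~\ref{s:words}. Let $n=J^5$ and $M=4C_4n$. Choose $\theta\in(0,1/10)$ with $15d_0^2\sqrt\theta M\le c_4n/2$.

Call $t$ \emph{bad} if there is a set $\mathcal Y_t$ of at most $e^{\theta M}$ words of length at most $n$ with
\[
\mathbb P\bigl(d(w_n(t),y(t))\le e^{-M}/2\text{ for some }y\in\mathcal Y_t\bigr)>J^{-2}.
\]
There are finitely many candidates for $\mathcal Y_t$, so it can be chosen measurably. Put $\mathcal Y_t=\emptyset$ if $t$ is not bad. We claim that the bad parameters occupy a proportion at most $J^{-2}$ of every arc $I$ as in Section~\ref{s:iso}.

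Suppose not. Then with probability at least $J^{-4}/2$, the word $w=w_n$ has the following property: for a proportion at least $J^{-4}/2\ge1/M$ of $t\in I$, the matrix $w(t)$ is within $e^{-M}/2$ of some $y(t)$ with $y\in\mathcal Y_t$.

Each of the $d_0^2$ entries of $w(t)$ is a real trigonometric polynomial of degree at most $m_0n$, bounded by $1$. By Bernstein's inequality, it differs on $I$ from its Taylor polynomial of degree $K=\lceil2M/J^4\rceil$ by at most $(m_0n|I|)^{K+1}\le e^{-M}/2$. For large $J$ we have $K=O(M^{1/5})\le M^{2/9}$.

After rescaling $I$ to $[0,1]$, we may therefore apply Theorem~\ref{thm:proj} to each entry, taking for $Y_t$ the corresponding entries of the matrices $y(t)$. It follows that the elements $\phi(w)$, for the words $w$ above, lie in at most $e^{c_4n/2}$ sets of diameter $O(e^{-M/2})\le e^{-C_4n}$. By Corollary~\ref{cor:arc}, their total probability is at most $e^{-c_4n/2}$. This is a contradiction for large $J$, and the claim is proved.

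By the Borel--Cantelli lemma, almost every $t$ is bad for only finitely many $J$. If $t$ is not bad, any union of $e^{\theta M}$ balls of radius $e^{-M}/4$ has $\mu^{(n)}$-measure at most $J^{-2}$. This bound persists under further convolution with $\mu$. Every large integer lies between $J^5$ and $2J^5$ for some $J$, so the proposition follows.
\end{proof}

For subspaces $U,U'\subseteq\End(\gfr)$ of the same dimension $m$, let $d(U,U')$ be the operator norm of the difference of their orthogonal projections. Left and right multiplication by $G$ preserve this distance. We need two geometric facts.

\begin{lem}\label{lem:grass}
Let $0<m<d_0^2$.
\begin{enumerate}
\item If $d(U,U')\ge\delta^2$ and $0<\delta<1$, then $U_{\delta^4}\cap U'_{\delta^4}$ lies in the $3\delta^2$-neighborhood of a subspace of dimension $m-1$.
\item There is an open set $\mathcal N$ of $m$-dimensional subspaces, invariant under conjugation and containing all conjugation invariant subspaces, such that $d(hU,U)\gg d(h,1)$ for all $U\in\mathcal N$ and $h\in G$.
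\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $v\in U$ be a top singular vector of the projection from $U$ to $U'^\perp$. Every $y\in U$ satisfies $\dist(y,U')\ge\delta^2|\langle y,v\rangle|$. So the subspace $U\cap v^\perp$ works.

For (2), let $U$ be invariant under conjugation. Then $\{h:hU=U\}$ is a closed normal subgroup of the adjoint group $G$. If it were all of $G$, then $U$ would be a two-sided ideal of $\End(\gfr)$, since $G$ spans this algebra by Burnside's theorem. So it is trivial.

Thus the conjugation invariant subspaces form a compact subset of the locus where left multiplication by $G$ is free. This locus is open, and on its compact subsets the orbit maps are uniformly bi-Lipschitz. We take for $\mathcal N$ a small metric neighborhood of this compact set.
\end{proof}

\begin{proposition}\label{prop:subspaces}
For almost every $(g_1,\dots,g_k)$ and every $0\le m<d_0^2$, the measure $\mu$ escapes from $m$-dimensional subspaces, with constants depending only on $G$ and $k$.
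\end{proposition}

\begin{proof}
The case $m=0$ is trivial. Suppose $\mu$ escapes from points and from $(m-1)$-dimensional subspaces with constants $\theta,C$. Let $N$ be large, and put $n=\lfloor N/3\rfloor$ and $\delta=e^{-Cn}$. Write the walk at time $N$ as $z=xgy$, with independent $x,y$ of law $\mu^{(n)}$ and $g$ of law $\mu^{(N-2n)}$.

Suppose that for some $\beta>0$ and infinitely many $N$, there is a family of at most $e^{\theta n/2}$ subspaces of dimension $m$ with the following property. On an event $\Omega$ of probability at least $\beta$, the point $z$ lies within $\delta^4$ of a member $U(z)$ of the family. We will derive a contradiction, which proves the claim with constants $\theta/7$ and $2C$.

Let $(g',y')$ be an independent copy of $(g,y)$. With probability at least $\beta^2$, both $(x,g,y)$ and $(x,g',y')$ belong to $\Omega$. In that case $x$ lies within $\delta^4$ of each of
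\[
U(xgy)(gy)^{-1}\qquad\text{and}\qquad U(xg'y')(g'y')^{-1}.
\]
If these two subspaces are $\delta^2$ apart, then by Lemma~\ref{lem:grass}(1) the point $x$ lies within $\delta$ of one of $e^{\theta n}$ subspaces of dimension $m-1$. These subspaces depend only on $g,y,g',y'$, so this happens with probability $o(1)$.

Fixing $(g',y')$ suitably, we obtain a function $V(x)$ with at most $e^{\theta n/2}$ values, and an event $\Omega_1\subseteq\Omega$ of probability at least $\beta^2/2$ on which
\[
d\bigl(U(z)(gy)^{-1},V(x)\bigr)\le\delta^2 .
\]
Repeat the argument for $\Omega_1$, with the roles of $x$ and $y$ exchanged. We obtain a function $V'(y)$, and an event $\Omega_2\subseteq\Omega_1$ of probability at least $\beta^4/8$, on which also $d((xg)^{-1}U(z),V'(y))\le\delta^2$. Put $V''(y)=V'(y)y^{-1}$. On $\Omega_2$ we have
\begin{equation}\label{eq:align}
d\bigl(x^{-1}V(x),\,gV''(y)g^{-1}\bigr)\le2\delta^2 .
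\end{equation}

Next we show that $\mathbb P\bigl(d(V_1,gV_2g^{-1})\le2\delta^2\bigr)\to0$, uniformly in $V_1$ and in $V_2\notin\mathcal N$. If not, pass to limits of $V_1$ and $V_2$. The law of $g$ converges weakly to the Haar measure. So for the limits, the set $\{g:gV_2g^{-1}=V_1\}$ has positive measure. This set is a coset of a closed subgroup, hence it is all of $G$. This contradicts $V_2\notin\mathcal N$.

It follows that $V''(y)\in\mathcal N$ on a part of $\Omega_2$ of probability at least $\beta^4/16$. Fixing $(g,y)$, we find $V_*\in\mathcal N$ such that $d(V(x),xV_*)\le2\delta^2$ for a set of $x$ of probability at least $\beta^4/16$. By Lemma~\ref{lem:grass}(2), two such $x$ with the same value of $V(x)$ are within $O(\delta^2)$ of each other. So this set is covered by $e^{\theta n/2}$ balls of radius $\delta$. This contradicts the escape from points.
\end{proof}

\section{Proof of the main theorems}\label{s:end}

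We return to the original group $G$ and its metric. Fix a tuple that generates a dense subgroup and satisfies Proposition~\ref{prop:subspaces} for hyperplanes, with constants $\theta$ and $C_5$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Start with $\mu^{(m)}$. As long as the preimage under $\Ad$ of the $e^{-C_5m}$-neighborhood of some hyperplane has mass greater than $e^{-\theta m}$, remove this mass. The process stops after fewer than $e^{\theta m}$ steps. By Proposition~\ref{prop:subspaces}, the remaining measure $\nu^m\le\mu^{(m)}$ has mass $1-o(1)$. It gives mass at most $e^{-\theta m}$ to every such neighborhood.

Let $\eta=D^{-4}$, $\alpha=1/8$ and $\kappa=\min(1,\theta/(5C_5))$. Let $\vare$ be given by Theorem~\ref{thm:flat}. Put
\[
m_j=\lfloor2^{-j}\log(1/\eta)/C_5\rfloor\qquad\text{for }0\le j\le T=\lceil\log_2(5/\vare)\rceil .
\]
Let $\nu'=\nu^{m_0}*\cdots*\nu^{m_T}$, and let $\check\nu'$ be its image under inversion. Finally, let $\nu$ be the normalization of $\check\nu'*\nu'$, which is a symmetric probability measure.

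We check \eqref{eq:NC} for $\nu$ and all its convolution powers. It is trivial for $\varrho\ge\eta^\vare$. For $\eta\le\varrho\le\eta^\vare$, choose $j$ with
\[
\tfrac15\log(1/\varrho)\le C_5m_j\le\tfrac12\log(1/\varrho).
\]
If $H$ is a proper closed connected subgroup, then $\Ad(H)$ lies in a hyperplane, because it is trivial or preserves the Lie algebra of $H$. So $\Ad(xH_\varrho y)$ lies within $O(\varrho)\le e^{-C_5m_j}$ of a hyperplane. The family of hyperplanes is invariant under translations on both sides. Hence the factor $\nu^{m_j}$ gives the bound $2e^{-\theta m_j}\le2\varrho^\kappa$, as required.

Theorem~\ref{thm:flat} can now be iterated. We obtain an integer $l=O(1)$ with $\|\nu^{(l)}_\eta\|_2^2\le\eta^{-1/8}$. Let $D\le\dim\pi\le D^2$. By \eqref{eq:LR} we have $|\widehat P_\eta(\pi)|\ge1/2$, and Parseval's identity gives
\[
\|\pi(\nu^{(l)})\|_\op^2\le4\eta^{-1/8}/\dim\pi\le4D^{-1/2}.
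\]
Let $\omega$ be the $40l$-fold convolution of $\check\nu'*\nu'$. Then $\omega\le\mu^{(N)}$ with $N\ll\log D$, the mass of $\omega$ is $1-o(1)$, and $\|\pi(\omega)\|_\op\le2^{40}D^{-10}\le D^{-8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $0<\vare<1/2$. Choose $D_*$ so large that the measure in Theorem~\ref{thm:gap} has mass at least $1-\vare$ for all $D\ge D_*$, and that $\sum_{\dim\pi\ge D_*}(\dim\pi)^{-2}\le\vare$. For small $\eta$ put
\[
D_j=\eta^{-2^{1-j}d_0}\qquad(0\le j\le T),
\]
where $T$ is the last index with $D_T\ge D_*$. Let $\omega_j\le\mu^{(N_j)}$ be given by Theorem~\ref{thm:gap} for $D_j$, and put $\rho_j=\mu^{(N_j)}-\omega_j$.

To make the lost mass summable, we allow $j+1$ attempts at the $j$-th scale. That is, we put
\[
\omega'_j=\mu^{((j+1)N_j)}-\rho_j^{(j+1)}=\sum_{i=0}^j\rho_j^{(i)}*\omega_j*\mu^{((j-i)N_j)} .
\]
This measure has mass at least $1-\vare^{j+1}$. Moreover $\|\pi(\omega_j')\|_\op\le2D_j^{-8}\le2(\dim\pi)^{-4}$ whenever $D_j\le\dim\pi\le D_j^2$. The total time is $\sum_j(j+1)N_j\ll\log(1/\eta)$, with a constant that depends only on $G$ and $k$.

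So for a suitable $C=C(G,k)$ and every $n\ge C\log(1/\eta)$, there is $m\ge\log(1/\eta)$ with
\[
\omega:=\omega'_0*\cdots*\omega'_T*\mu^{(m)}\le\mu^{(n)},\qquad\omega(G)\ge1-2\vare .
\]
Let $f=P_{\eta-2\eta^2}*P_{\eta^2}*P_{\eta^2}$. This function is supported in $1_\eta$ and bounded by $(1+o(1))/|1_\eta|$. Therefore
\begin{equation}\label{eq:minor}
\mu^{(n)}(x_\eta)\ge(1-o(1))\,|1_\eta|\,(\omega*f)(x).
\end{equation}
By Fourier inversion, for every $x\in G$ we have
\[
|(\omega*f)(x)-\omega(G)|\le\sum_{\pi\ne1}(\dim\pi)^2\,\|\pi(\omega)\|_\op\,\|\pi(f)\|_\op .
\]
We split this sum into three ranges.
\begin{itemize}
\item There are finitely many $\pi$ with $\dim\pi<D_T$, and $D_T<D_*^2$. Thanks to the factor $\mu^{(m)}$, they contribute $o(1)$.
\item Those with $D_T\le\dim\pi\le D_0^2$ contribute at most $2\sum(\dim\pi)^{-2}\le2\vare$.
\item By \eqref{eq:parseval}, the remaining ones contribute at most $D_0^{-2}\|P_{\eta-2\eta^2}\|_2\|P_{\eta^2}\|_2^2\ll\eta^{3d_0/2}$.
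\end{itemize}
Hence $\omega*f\ge1-4\vare-o(1)$ everywhere. As $\vare$ is arbitrary, \eqref{eq:minor} proves the first assertion.

Finally, $\mu^{(n)}_\eta(x)=\mu^{(n)}(x_\eta)/|1_\eta|$ is a probability density that is everywhere at least $1-o(1)$. So it converges to $1$ in $L^1$.
\end{proof}

\end{document}
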